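\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\CC}{\mathcal C}

\title[Ergodicity of Markov dynamics]{Ergodicity of complex Markov dynamics outside the quasifuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of the modular group on the complex Markov surface $x^2+y^2+z^2=xyz$, which is the character variety of the once-punctured torus. The action is known to be properly discontinuous on the quasifuchsian space. We prove that it is ergodic on the whole complement. The proof uses a distinguished path on the Markov tree, its Lyapunov exponent, and the scaling limit of the dynamics at the singular point of the surface.
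\end{abstract}

\maketitle

\section{Introduction}

Markov \cite{Markov} showed in 1880 that the positive integer solutions of his equation form a single orbit of Vieta involutions and permutations. We are interested in the orbits of the complex solutions, which form the {\it Markov surface}
$$
X=\{(x,y,z)\in\mathbb C^3:\ x^2+y^2+z^2=xyz\}.
$$
The involution $(x,y,z)\to(x,y,xy-z)$ and the permutations generate a group $\Gamma^*\cong PGL_2(\mathbb Z)$ of automorphisms of $X$. It preserves the measure
$$
\nu=\left|\frac{dx\wedge dy}{2z-xy}\right|^2 .
$$

A non-zero point of $X$ has the form $(\tr A,\tr B,\tr AB)$, where $A,B\in SL_2(\mathbb C)$ have a parabolic commutator. Thus $X$ parametrises the type-preserving representations of the fundamental group of the once-punctured torus, and the mapping class group acts through a subgroup of index two in $\Gamma^*$. The quasifuchsian representations form an invariant open set $\QF\subset X$, on which the action is properly discontinuous.

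What happens on the rest of $X$? The expectation that the action there is chaotic, and in particular ergodic, goes back to Bowditch \cite{Bowditch} and Goldman \cite{Goldman2}; for recent accounts of this circle of problems see \cite{CMS,RR2}.

For real characters of the one-holed torus the ergodic theory was worked out by Goldman \cite{Goldman}. The results known to us on the complex surface $X$ are topological. Bowditch \cite{Bowditch} found a neighbourhood of the origin where his trace conditions for proper discontinuity fail, and Ng and Tan \cite{NT} showed that one coordinate of modulus less than $1/2$ is enough for this. Cantat \cite{Cantat} constructed an orbit accumulating both at the origin and on the boundary of $\QF$. Rebelo and Roeder \cite{RR} proved that the Julia set of the action has interior points and contains a dense orbit.

Our main result answers the question of ergodicity.

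\begin{Theorem}\label{main}
Every subgroup $\Gamma\subset\Gamma^*$ of finite index, in particular the mapping class group of the punctured torus, acts ergodically on $(X\setminus\QF,\nu)$.
\end{Theorem}

Consequently, almost every orbit outside $\QF$ is dense in the complement of $\overline{\QF}$. The first half of the proof is the following statement.

\begin{Theorem}\label{origin}
The orbit of almost every point of $X\setminus\QF$ accumulates at the origin.
\end{Theorem}

Spalding and Veselov \cite{SV} studied Markov dynamics path by path on the binary tree, comparing it with the Euclid tree by a $\cosh$ substitution (cf.\ Zagier \cite{Zagier}) and attaching a Lyapunov exponent to a path. For complex triples the Euclidean algorithm can be applied to the {\it arguments} of the numbers, and it selects the path. We show that if the orbit stays away from the origin, then this path is well defined. Either the numbers on it grow, and the group is quasifuchsian, or the linearised dynamics along it has a positive Lyapunov exponent, which is possible only on a null set.

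The second half of the proof is local. Near the origin the group approximates all volume preserving complex affine maps, and we show that this forces invariant functions to be constant.

The language of complex Markov trees is due to Bowditch \cite{Bowditch}, and the triangulations of Section 4 are those of Gu\'eritaud \cite{Gueritaud}. Other borrowed ideas are credited where they appear.

\section{Complex Markov tree and descent to the origin}

A point $\phi\in X$ assigns complex {\it values} to the regions of the complement to the planar binary tree, so that the three values at each vertex form a point of $X$. We denote a region and its value by the same letter. If an edge separates the regions $a,b$ and has the regions $c,d$ at its ends, then
\begin{equation}\label{vieta}
c+d=ab,\qquad cd=a^2+b^2 .
\end{equation}
The group $\Gamma^*$ acts by the symmetries of the tree. Changing the signs of two coordinates of $\phi$ changes only the signs of the values, and preserves $\nu$ and $\QF$.

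We call $\phi$ {\it generic} if none of its values is real, purely imaginary or of modulus $\sqrt2$, and no two values have the same modulus. Almost every $\phi$ is generic. A value is {\it small} if its modulus is at most $2$. A vertex is a {\it sink} if each of the three Vieta involutions increases the modulus of the value it changes.

The neighbours $x_n$, $n\in\mathbb Z$, of a region $b\notin[-2,2]$ satisfy $x_{n+1}+x_{n-1}=bx_n$. Together with the Markov equation this gives (see \cite{Bowditch})
\begin{equation}\label{fan}
b=2\cosh h,\qquad x_n=2\coth h\,\cosh t_n,\qquad t_n=t_0+nh,
\end{equation}
where $h=u+iv$, $u>0$. We will write $t_n=\xi_n+i\eta_n$ and
$$
U=\cosh 2u,\quad V=\cos 2v,\quad S=|\sinh h|^2=\frac{U-V}2,\quad T=|\tanh h|^2=\frac{U-V}{U+V},
$$
$$
N(\xi+i\eta)=|\cosh(\xi+i\eta)|^2=\sinh^2\xi+\cos^2\eta .
$$
Then $|b|^2=2(U+V)$ and
\begin{equation}\label{mod}
|x_n|^2=4N(t_n)/T=|b|^2N(t_n)/S .
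\end{equation}

Let $\CC\subset X$ be the closed invariant set of the points all of whose values have modulus at least $\sqrt2$. The following descent refines those of \cite{Bowditch,NT}.

\begin{prop}\label{descent}
The $\Gamma$-orbit of a generic point $\phi\notin\CC$ accumulates at the origin.
\end{prop}

\begin{proof}
Let $|b|^2\le 2-2\delta$ with $\delta>0$. Then $1-V\ge U+\delta$, so $V<0$ and $U\le2$. Choose the numbering so that $|\xi_0|\le u/2$. In the identity
$$
N(t_1)+N(t_{-1})-2VN(t_0)=2S\cosh2\xi_0
$$
all coefficients on the left are positive. Hence for some $n\in\{0,\pm1\}$
$$
\frac{|x_n|^2}{|b|^2}\le\frac{\cosh u}{1-V}\le\frac U{U+\delta}\le\frac2{2+\delta}.
$$
Repeating this we find values $b\to0$. For these $\coth h\to0$, so $(b,x_0,x_1)\to0$. This proves the claim for $\Gamma^*$. It follows for $\Gamma$, since the index is finite and $\Gamma^*$ fixes the origin.
\end{proof}

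\begin{Lemma}[\cite{Bowditch}]\label{escape}
Suppose that in (\ref{vieta}) we have $|a|,|b|>2$ and $|c|>|d|$. Then $|c|>|ab|/2$, and the next two edges on the side of $c$ satisfy the same assumptions. In particular, there are no small values and no sinks on this side.
\end{Lemma}

Indeed, $2|c|>|c+d|=|ab|$, so $|c|>\max(|a|,|b|)$ and $|ac-b|>2|c|-|b|>|b|$. We call such an edge, directed towards $c$, {\it escaping}.

\section{Good paths}

We say that an edge between the regions $a,b$ is {\it good} if
$$
\re a>0,\qquad \re b>0,\qquad \re(a/b)>0,\qquad \im a\cdot\im b<0 .
$$
A directed good edge with a non-real value $c$ ahead is continued by the {\it sign rule}: $c$ replaces that one of $a,b$ whose imaginary part has the same sign as $\im c$. For large values $c\approx ab$, so this is the Euclidean algorithm for the pair $|\arg a|,|\arg b|$. If $b$ is the region which is kept, then the new edge is good precisely when $\re(c/b)>0$.

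\begin{prop}\label{path}
Let $\phi\in\CC$ be generic. After a change of signs there is a bi-infinite path consisting of good edges. It has an initial edge $e_0$ such that each of its other edges with $|a|,|b|>2$ is escaping in the direction away from $e_0$, with at most one exception, which is adjacent to $e_0$ and occurs only if there are no small values.
\end{prop}

We need two lemmas, according to the size of the region which is kept.

\begin{Lemma}\label{large}
Let the edge (\ref{vieta}) be good and $|b|>2$. If $|a|\le|b|$ or $|c|\ge|d|$, then $\re(c/b)>0$.
\end{Lemma}

\begin{proof}
By complex conjugation we may assume that $\arg a=\theta$, $\arg b=-\beta$, where $\theta,\beta>0$ and $\omega=\theta+\beta<\pi/2$. The numbers $\zeta_1=c/b$, $\zeta_2=d/b$ have the sum $a$ and the product $P=1+r^2e^{2i\omega}$, where $r=|a/b|$.

Let $r\le1$. We use the identity
$$
\re\zeta_1\,\re\zeta_2\,|\zeta_1+\bar\zeta_2|^2=\re a\,\re(a\bar P)-(\im P)^2 .
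$$
Here $\re(a\bar P)\ge|a|r^2(\cos\theta+\cos(\theta+2\beta))=2|a|r^2\cos\omega\cos\beta$. Since $\cos\theta\cos\beta\ge\cos\omega$, the right hand side of the identity is at least $(2|b|^2-4)r^4\cos^2\omega>0$. So $\re\zeta_1$ and $\re\zeta_2$ have the same sign, and their sum is positive.

Now let $|\zeta_1|\ge|\zeta_2|$, that is $2\re(\zeta_1\bar a)\ge|a|^2$, and suppose that $\zeta_1=-\kappa+i\tau$ with $\kappa\ge0$. Then $2\tau\ge|a|^2/\im a\ge\im a$, so
$$
r^2\sin2\omega=\im\big(\zeta_1(a-\zeta_1)\big)=\tau\re a+\kappa(2\tau-\im a)\ge\tfrac12|a|^2\cot\theta .
$$
Thus $|b|^2\cot\theta\le2\sin2\omega<4\cot\theta$, which contradicts $|b|>2$.
\end{proof}

\begin{Lemma}\label{small}
Let $\phi\in\CC$ be generic and let $b$ be a small value with $\beta=\arg b\in(0,\pi/2)$. There are a sign $\epsilon=\pm1$ and real numbers $\Theta_n$ such that $x_n/b=\epsilon|x_n/b|e^{i\Theta_n}$ and
\begin{enumerate}
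\item $|\Theta_{n+1}-\Theta_n|<\pi$ for all $n$;
\item $\Theta_n>-\pi/2$ for all $n$;
\item $\Theta_n<\pi/2$ if $x_n$ is small;
\item if $|x_n|^2\ge\frac9{10}|b|^2$ for all $n$, then $\Theta_n<-\beta$ for some $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We can take $0<v<\pi/2$. The assumptions mean that $1<U+V\le2$, so $T/2<S\le T$, and that $N(t_n)>T/2$ for all $n$. The value $x_n$ is small if and only if $N(t_n)\le T$. We will use repeatedly that $\sinh^2$ is superadditive on $[0,\infty)$ and $\sin^2$ is superadditive on $[0,\pi/2]$.

Choose the numbering so that $\xi_{-1}<0\le\xi_0$. If $[\eta_{-1},\eta_0]$ contained a zero of the cosine, superadditivity would give $N(t_0)+N(t_{-1})\le\sinh^2u+\sin^2v=S\le T$, which is false. Shifting all $t_n$ by a multiple of $\pi i$, which produces the sign $\epsilon$, we may therefore assume that
$$
-\pi/2<\eta_{-1}<\eta_0<\pi/2 .
$$
Note also that
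\begin{equation}\label{two}
N(t_0)+N(t_{-1})\le\sinh^2u+1+\cos v .
\end{equation}

Put $t_n^*=t_n$ for $n\ge0$ and $t_n^*=-t_n$ for $n<0$. We obtain two progressions with the difference $h$ and the first terms in $[0,u]+i(v-\pi/2,\pi/2)$. For $\re t\ge0$ let
$$
\alpha(t)=\im t+\operatorname{Arg}(1+e^{-2t}),
$$
which is an argument of $\cosh t$. For $\re t>0$ the numbers $\alpha(t)$ and $\im t$ either coincide or lie between the same two consecutive multiples of $\pi/2$. Let $\psi=\arg\sinh h\in(0,\pi/2)$, so that $\tan\psi=\coth u\tan v$, and define
$$
\Theta_n=\alpha(t_n^*)-\psi .
$$
Claim (1) follows from $v<\pi/2$ and $|\alpha(t_0^*)|,|\alpha(t^*_{-1})|<\pi/2$.

(2) The $k$-th term $\xi+i\eta$ of either progression has $\xi\le ku$ and $\eta>kv-\pi/2$. If $\eta\ge0$, then $\alpha\ge0$. Otherwise
$$
\tan|\alpha|=\tanh\xi\tan|\eta|<k\tanh u\cot kv\le\tanh u\cot v=\tan(\pi/2-\psi).
$$

(3) Let $\Theta_n\ge\pi/2$ and write $t_n^*=\xi+i(\pi/2+\eta)$. Then $\eta>0$, so this is not a first term, and $\xi\ge u$. If $\eta<v$, then $\tan(\alpha-\pi/2)=\coth\xi\tan\eta<\tan\psi$, contrary to the assumption. So $\eta\ge v$, our term is at least the third one, and $\xi\ge2u$. We have to prove that
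$$
N(t_n)=\sinh^2\xi+\sin^2\eta>T .
$$

{\it Case $v\ge\pi/3$.} From (\ref{two}) and $V\le-1/2$ we get
$$
1+\frac1{U-1/2}\le T<\frac U2+1 .
$$
Hence $U^2-U/2>2$ and $\sinh^2\xi\ge U^2-1>U/2+1>T$.

{\it Case $\eta\le\pi/2$.} By superadditivity $N(t_n)\ge N(t_n^*-h)+S>T$.

{\it Case $v<\pi/3$, $\eta>\pi/2$.} Here $T=1-2V/(U+V)<2$. We also have $T\ge4\sin^2(v/2)$, because $T\ge\tan^2v$ if $V\ge0$, and $T\ge1-V=2\sin^2v$ if $V\le0$.

The line $t_n^*+\mathbb Rh$ meets the imaginary axis between $\pm i\pi/2$, at a distance $\delta\le\pi/2$ from the nearer of these two points. Thus $\xi\ge(\eta+\delta)u/v$. Take $t\in t^*_n+\mathbb Zh$ whose imaginary part is within $v/2$ of that of the nearer point. Then
$$
|\re t|\le(\delta+v/2)\frac uv\le\rho\,\xi,\qquad \rho=\frac{\pi+v}{\pi+2\eta}<1 .
$$
Therefore $T/2<N(t)\le\rho^2\sinh^2\xi+T/4$, that is $\sinh^2\xi>T/4\rho^2$. Put $e=\eta-\pi/2$, so that $1/2\rho=(\pi+e)/(\pi+v)$. If $e\ge v$ we are done. Otherwise the claim follows from
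$$
T\Big(1-\frac1{4\rho^2}\Big)\le\frac{4(v-e)}{\pi+v}\le1-\frac ev\le1-\frac{3e}\pi\le\cos^2e=\sin^2\eta .
$$

(4) Suppose that $\Theta_0,\Theta_{-1}\ge-\beta$. Since $\psi-\beta=\arg\tanh h$, both first terms $\xi+i\eta$ satisfy $\tanh\xi\tan\eta\ge\sin2v/\sinh2u$. Their sum is $h$, so the product of the two left hand sides is at most $\tanh^2(u/2)\tan^2(v/2)$. With $C=\cos v$ this gives $(\cosh u-1)\cosh u\ge(1+C)C$, whence $\sinh^2u\ge2C+C^2$. On the other hand, (\ref{mod}) and (\ref{two}) give
$$
\tfrac95(\sinh^2u+1-C^2)\le\sinh^2u+1+C .
$$
Together these imply $\frac45+\frac35C-C^2\le0$, which is impossible for $0\le C\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{path}]
Suppose first that there are small values. Choose a small $b_0$ such that $|b_0|^2$ is within the factor $10/9$ of the infimum of the squared moduli of all values. Changing signs and conjugating if necessary, we may assume that Lemma \ref{small} applies to $b_0$ with $\epsilon=1$. By (2) and (4) there is a neighbour $x_n$ with $-\pi/2<\Theta_n<-\beta$. The edge $e_0$ between $b_0$ and $x_n$ is good.

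We continue it in both directions by the sign rule. Suppose that all edges up to $(a,b)$ are good, $c$ is ahead, and $b$ is to be kept. If $|a|,|b|>2$, then $|c|>|d|$ by Lemma \ref{escape}, since $b_0$ is behind us. So for $|b|>2$ the next edge is good by Lemma \ref{large}.

Let $b$ be small, and say $\im b>0$. The neighbours $x_k,\dots,x_n=a$ of $b$ met so far all satisfy $\re(x_j/b)>0$. Indeed, each of them either forms a good edge with $b$ or has been replaced by $b$, and then lies in the same quadrant. We claim that $\epsilon=1$ and $|\Theta_j|<\pi/2$ for one of these $j$. For $b=b_0$ this holds by construction. Otherwise, by (2) and (3), it is enough to find a small $x_j$. If $b$ is the second region of $e_0$, take $b_0$. If $b$ first appeared at the end of the edge $(x_k,x_{k+1})$, then one of $x_k,x_{k+1}$ is small, since otherwise this edge is escaping and $|b|>2$.

By (1) it follows that $|\Theta_j|<\pi/2$ for all $k\le j\le n$. Moreover $\Theta_n<-\beta$, as $\im a<0$. By (1) and (2) the argument $\Theta_{n+1}+\beta$ of $c$ lies in $(\beta-\pi/2,\pi)$. Since $\im c<0$, it lies in $(\beta-\pi/2,0)$, and the next edge is good.

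Now suppose that there are no small values. Then only finitely many values have modulus below any given bound \cite[Theorem 2]{Bowditch}, so there is a sink $(a,b,c)$. The numbers
\begin{equation}\label{prob}
p_a=\frac a{bc},\qquad p_b=\frac b{ca},\qquad p_c=\frac c{ab}
\end{equation}
have the sum $1$ and real parts less than $1/2$. Hence their arguments $P_a,P_b,P_c$ lie in $(-\pi/2,\pi/2)$. After a change of signs $\arg c=-(P_a+P_b)/2$, and similarly for $a,b$. So $a,b,c$ and their ratios have positive real parts.

The three arguments cannot all be positive. Otherwise, since $\im(p_a+p_b+p_c)=0$, one of the $P$'s, say $P_c$, is positive, and $P_a,P_b<-P_c$. This leads to the contradiction
$$
\im p_c=-\im(p_a+p_b)>\re(p_a+p_b)\tan P_c>\im p_c .
$$
Similarly, they cannot all be negative. Thus two edges at the sink are good. We take one of them as $e_0$ and continue both away from the sink, using Lemmas \ref{escape} and \ref{large}.
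\end{proof}

A good path cannot follow the boundary of a non-real region $b$ forever. Indeed, the ratios of its consecutive neighbours tend to the non-real number $e^h$, so these neighbours cannot stay in one quadrant.

We will need the linearised dynamics along a good path. Represent a directed edge by the triple $(a,b,d)\in X$, where $\im a>0$ and $d$ is the value behind. The sign rule is the map
$$
\sigma(a,b,d)=(c,b,a)\ \text{ if }\im c>0,\qquad \sigma(a,b,d)=(a,c,b)\ \text{ if }\im c<0 .
$$
In the local coordinates $s_1=\log(a/b)$, $s_2=\log(d/b)$ on $X$ its two branches are
\begin{equation}\label{coord}
(s_1,s_2)\to(s_2',s_1)\quad\text{and}\quad(s_1,s_2)\to(s_1-s_2',-s_2'),
\end{equation}
where $s_2'=\log(1+e^{2s_1})-s_2$. Both have Jacobian $1$. For a tangent vector $w=(w_1,w_2)$ put $Q(w)=\im(w_1\bar w_2)$. A direct calculation gives, for both branches,
\begin{equation}\label{mono}
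Q(D\sigma\,w)=Q(w)+2\im\mu\,|w_1|^2,\qquad \mu=\frac{a^2}{a^2+b^2}.
\end{equation}
On a good edge $\im\mu>0$, so $Q$ is non-decreasing along a good path.

\section{Escaping paths and quasifuchsian groups}

\begin{prop}\label{qf}
If the path of Proposition \ref{path} meets only finitely many small values, then $\phi\in\QF$.
\end{prop}

The path has escaping edges $e_-$, $e_+$ pointing to its two ends, and we may take them so far apart that they have no common region. Let $B$ be a ball around $\phi$ in which they remain escaping and the segment from $e_-$ to $e_+$ remains good. For any point of $B$ we continue this segment in both directions by the sign rule. By Lemmas \ref{escape} and \ref{large} each half of the path is good, and it is either infinite or stops at a real value $c>2$.

\begin{Lemma}\label{rigid}
The points of $B$ for which both halves are finite are dense in $B$.
\end{Lemma}

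\begin{proof}
We first show that a holomorphic disc in $B$, along which neither half of the path changes, is constant. Let $\delta_a$ denote the logarithmic derivative of the value $a$ at some point of the disc, so that $w=(\delta_a-\delta_b,\delta_d-\delta_b)$. Then $|Q|$ is twice the area of the triangle $\delta_a,\delta_b,\delta_d$. Differentiating the Markov equation we get, in the notation (\ref{prob}),
\begin{equation}\label{lin}
(2p_a-1)\delta_a+(2p_b-1)\delta_b+(2p_c-1)\delta_c=0 .
\end{equation}
We claim that $Q\to0$ at both ends.

Consider an infinite half. Its values have positive real part on the whole disc, so their logarithmic derivatives at our point are uniformly bounded by the Schwarz lemma. By Lemma \ref{escape} we have $a,b\to\infty$ and $p_a,p_b\to0$, so (\ref{lin}) becomes the Euclid rule $\delta_c=\delta_a+\delta_b+o(1)$. If the monotone quantity $Q$ had a non-zero limit, then $(\delta_a,\delta_b)$ would stay in a compact set of real bases of $\mathbb C$. But $k$ steps multiply this basis, up to $o(1)$, by a product of $k$ matrices
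$$
\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix},
$$
and the sum of the entries of such a product is at least $k+2$. For large $k$ this is a contradiction.

Consider a finite half, ending at the vertex $(a,b,c)$. The value $c$ is real on the disc, so it is constant. We prolong the path along the edges $(x_n,c)$, $n\ge0$, where $x_{-1}=b$, $x_0=a$. By (\ref{fan}) with real $h$, all these $x_n$ lie in the open first quadrant. So $\im\mu>0$ still holds. Since $\delta_c=0$ and $\delta_{x_n}$ converges, $Q\to0$.

Now (\ref{mono}) gives $\delta_a=\delta_b$ on every edge of the path, and then (\ref{lin}) gives $\delta_a=0$. So the disc is constant.

Suppose that a ball $B'\subset B$ has no points with both halves finite. If one half is finite at some point of $B'$, take a small non-constant disc through this point on which the last value is constant. If not, take any non-constant disc in $B'$. A half which is infinite at all points of the disc does not change, since the imaginary parts which determine it never vanish. This contradicts what we have just proved.
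\end{proof}

\begin{Lemma}\label{disc}
If both halves are finite, then the representation is discrete and faithful.
\end{Lemma}

\begin{proof}
We use the standard dictionary (see \cite{ASWY,Bowditch2,Gueritaud}). The regions correspond to the simple arcs joining the puncture to itself, the vertices to the ideal triangulations of the torus, and the edges to the flips. Send the punctures of the universal cover to the corresponding parabolic fixed points in $\mathbb CP^1$. Then the quadrilateral $z_1z_2z_3z_4$ with consecutive sides of types $a,b,a,b$ satisfies
\begin{equation}\label{cross}
\frac{(z_1-z_2)(z_3-z_4)}{(z_2-z_3)(z_1-z_4)}=\frac{a^2}{b^2}.
\end{equation}

Write $\theta_a=\arg a$. For an edge of our path with $\theta_a>0>\theta_b$ the points $z_i$ span an ideal tetrahedron. It has the shape of the Euclidean triangle with the sides $a^2$, $b^2$, $cd=a^2+b^2$. Its dihedral angles along the edges of types $a$, $b$, and $c$ or $d$ are respectively
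$$
\theta_c+\theta_d-2\theta_b,\qquad 2\theta_a-\theta_c-\theta_d,\qquad \pi-2(\theta_a-\theta_b).
$$
The regions with positive argument all lie on one side of the path, so these tetrahedra are coherently oriented. We stack them in the order of the path.

Let $\theta_a>0$, let $(a,x_1),\dots,(a,x_k)$ be the edges of the path along $a$, and put $\theta_j=\arg x_j$. The angle of the stack around the arc $a$ is
$$
\pi-2(\theta_0-\theta_1)+2\sum_{j=1}^k(\theta_{j+1}+\theta_{j-1}-2\theta_j)+\pi-2(\theta_{k+1}-\theta_k)=2\pi,
$$
and similarly for $\theta_a<0$. For the three arcs at the last vertex $(a,b,c)$, where $\theta_c=0$, the same summation without the closing tetrahedron gives the angles
\begin{equation}\label{top}
\pi-2\theta_b,\qquad \pi+2\theta_a,\qquad \pi-2(\theta_a-\theta_b).
\end{equation}

Cut the top surface of the stack along the arc $c$. We get an annulus, whose holonomy we may take to be $z\to\lambda z$ with $\lambda>1$, because $c>2$. It lifts to a strip of ideal triangles with the vertices $\lambda^np$ and $\lambda^nq$. The points $0,p,q$ are not collinear, since by (\ref{cross}) the strip has non-real cross-ratios. So the Euclidean triangles with the same vertices tile a sector of angle less than $\pi$. Let $W$ be the part of the upper half-space lying over the closed sector and above the strip, taken modulo $z\to\lambda z$.

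Apart from the vertical axis, $W$ consists of two ideal tetrahedra with a vertex at $\infty$. Hence its total angles $A_a,A_b,A_c$ along the arcs $a,b,c$ are positive and have the sum $2\pi$. If $W$ were on the same side of the strip as the stack, then $A_a,A_b$ would be the first two angles in (\ref{top}), whose sum exceeds $2\pi$. So $W$ is on the other side, and
$$
A_a=\pi+2\theta_b,\qquad A_b=\pi-2\theta_a,\qquad A_c=2(\theta_a-\theta_b).
$$
After attaching $W$ the angles around $a$ and $b$ become $2\pi$, and the angle along $c$ becomes $\pi$. The new boundary is totally geodesic except along the axis, where it is convex.

Do the same at the other end. The result is a hyperbolic manifold with locally convex boundary, which is homotopy equivalent to the punctured torus and has our representation as its holonomy. It is complete, because it is compact outside the cusp and the cusp has parabolic holonomy. The developing map of such a manifold is an embedding \cite[I.1.4]{CEG}, and the claim follows.
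\end{proof}

The discrete faithful representations form a closed subset of $X$ \cite{Jorgensen}, whose interior is $\QF$ \cite{Sullivan}. By Lemmas \ref{rigid} and \ref{disc} this subset contains $B$, which proves Proposition \ref{qf}.

\section{Lyapunov exponents of the remaining paths}

\begin{prop}\label{null}
The generic $\phi\in\CC$ for which the path of Proposition \ref{path} meets infinitely many small values form a null set.
\end{prop}

\begin{proof}
{\it Step 1: a finite invariant measure.} Consider a half of the path with infinitely many small values. It has no escaping edges, so each of its edges has a small region. Let $(a,b)$ be a sufficiently distant edge with small $b$. The edges by which the path arrives at $b$ and leaves $b$ also have small regions. So $a=x_n$ lies between two small neighbours of $b$, possibly coinciding with one of them. Hence $\sinh^2\xi_n\le T$, and (\ref{mod}) gives $|a|^2\le4+4/T$. Thus
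\begin{equation}\label{W}
|b|\le2,\qquad(|a|^2-4)\,|b^2-4|\le16 .
\end{equation}

Let $Z$ be the set of generic $(a,b,d)\in\CC$ such that all forward iterates under $\sigma$ are good and satisfy (\ref{W}), possibly with $a$ and $b$ interchanged. It is enough to prove that $\nu(Z)=0$.

The measure of $Z$ is finite. Indeed, a bounded part of $\CC$ has finite measure. For $|a|>10$ the quantity $\zeta=(a^2-4)(b^2-4)$ satisfies $|\zeta|\le32$ by (\ref{W}), and $(c-d)^2=\zeta-16$. In the coordinates $(a,\zeta)$ the density of $\nu$ is therefore $O(|a|^{-4}|\zeta-16|^{-1})$, which is integrable.

The map $\sigma:Z\to Z$ is injective, since the sign of the imaginary part of the third coordinate of the image identifies the branch. It preserves $\nu$, so it is invertible modulo null sets. Suppose that $\nu(Z)>0$.

{\it Step 2: the exponent is positive.} On $Z$ we have $|\mu|\le3$, because $|cd|\ge2$ and one of $|a|^2,|b|^2$ is at most $4$. So the branches (\ref{coord}) extend to balls of a fixed radius around the points of $Z$, with uniformly bounded first and second derivatives.

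The first coordinates of $w$ and $D\sigma\,w$ determine $w$. Hence (\ref{mono}) implies that
$$
Q(D\sigma^2w)\ge Q(w)+\kappa(\phi)|w|^2\ge(1+\kappa(\phi))\,Q(w)
$$
with a positive measurable function $\kappa$. By Birkhoff's theorem every vector with $Q(w)>0$ grows exponentially, for almost every $\phi\in Z$. (This is Wojtkowski's cone argument \cite{Woj}.) The Lyapunov exponents of $D\sigma$ are therefore $\pm\chi(\phi)$ with $\chi>0$.

Put $\varepsilon=\chi/10$. By the Oseledets--Pesin reduction theorem \cite{BP} there are measurable frames in which $D\sigma$ is diagonal, with entries satisfying $|\lambda_1|\ge e^{\chi-\varepsilon}\ge|\lambda_2|$. The norms of the frame matrices and of their inverses are bounded by a function $\ell\ge1$ with $\ell(\sigma^{\pm1}\phi)\le e^\varepsilon\ell(\phi)$.

{\it Step 3: rescaling.} Fix a constant vector $w$ with $Q(w)>0$. Choose $\ell_0$ so that the set $Z_0\subset Z$, where $\ell,|a|,|b|,|d|\le\ell_0$, has positive measure. By the theorems of Fubini, Lebesgue and Birkhoff there is $\phi\in Z_0$ such that
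\begin{itemize}
\item $0$ is a density point of $\{\zeta\in\mathbb C:\phi+\zeta w\in\CC\}$, the sum being taken in the coordinates $(s_1,s_2)$;
\item the orbit of $\phi$ visits $Z_0$ with positive frequency;
\item the first component of $w$ in the frame at $\phi$ is non-zero.
\end{itemize}
Let $\gamma_n\in\Gamma^*$ be the composition of the first $n$ branches of $\sigma$ used by $\phi$, and put
$$
J_n=\prod_{k<n}|\lambda_1(\sigma^k\phi)|,\qquad G_n(\zeta)=\gamma_n(\phi+\zeta w/J_n).
$$
We claim that for some $r>0$ the maps $G_n$ with $\sigma^n\phi\in Z_0$ are uniformly bounded on $|\zeta|<r$.

Let $E_kJ_k/J_n$ be the distance from $\gamma_k(\phi+\zeta w/J_n)$ to $\sigma^k\phi$ in the $k$-th frame, and let $\ell_k=\ell(\sigma^k\phi)$. As long as $\ell_kE_kJ_k/J_n$ is small, Taylor's formula gives
$$
E_{k+1}\le E_k+K\ell_k^3\,\frac{J_k}{J_n}\,E_k^2,\qquad
\ell_k^3\,\frac{J_k}{J_n}\le\ell_0^3\,e^{-(\chi-4\varepsilon)(n-k)},
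$$
with a constant $K$. The coefficients have a bounded sum and $E_0=O(|\zeta|)$. So for small $r$ we obtain by induction $E_k\le2E_0$ for all $k\le n$, as claimed.

By positive frequency, there are arbitrarily large $m$ such that both $\sigma^n\phi$ and $\sigma^{n+m}\phi$ lie in $Z_0$ for infinitely many $n$. Fix such an $m$. Along a subsequence $\gamma_{n+m}\gamma_n^{-1}$ is a fixed automorphism $\gamma$, and $\gamma G_n$ converges to a holomorphic map $G$ of the disc $|\zeta|<r$ to $X$. Since $\CC$ is closed and invariant, and $0$ is a density point, the image of $G$ lies in $\CC$.

Thus $1/a,1/b,1/d$ are bounded by $1$ on this disc. Cauchy's estimate gives $|G'(0)|\le4\ell_0/r$ in the coordinates $(s_1,s_2)$. On the other hand, $|G'(0)|\ge K'e^{(\chi-\varepsilon)m}$ with $K'>0$ independent of $m$. For large $m$ this is a contradiction.
\end{proof}

By Propositions \ref{path}, \ref{qf} and \ref{null} the set $\CC\setminus\QF$ is null. Together with Proposition \ref{descent} this proves Theorem \ref{origin}.

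\section{Markov dynamics near the origin and ergodicity}

We start with a general lemma. The use of a negative Sobolev norm for volume preserving maps follows DeWitt and Dolgopyat \cite{DD}. Here we need a local version, which is stable under perturbation.

\begin{Lemma}\label{affine}
Let $f_k$ be bounded measurable functions defined on balls exhausting $\mathbb C^2$. Suppose that for every affine map $A\in SL_2(\mathbb C)\ltimes\mathbb C^2$ there are holomorphic maps $g_k\to A$, converging locally uniformly, such that on each compact set $f_k\circ g_k=f_k$ almost everywhere for large $k$. Then for large $k$ the function $f_k$ is almost everywhere constant on the unit ball.
\end{Lemma}

\begin{proof}
Identify $\mathbb C^2$ with $\mathbb R^4$ and use the norm
$$
\|F\|^2=\int\frac{|\hat F(\xi)|^2}{1+|\xi|^2}\,d\xi
$$
of the Sobolev space $H^{-1}$. Fix a smooth compactly supported $\chi\ge0$, positive on the unit ball, whose translates $\chi_j$, $j\in\mathbb Z^4$, have the sum $1$. Let $\tilde\chi$ be a smooth compactly supported function equal to $1$ near the support of $\chi$, with translates $\tilde\chi_j$. By duality with $H^1$,
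\begin{equation}\label{loc}
\Big\|\sum_{j\in I}\chi_jF\Big\|^2\le C\sum_{j\in I}\|\chi_jF\|^2,\qquad\sum_j\|\tilde\chi_jF\|^2\le C\|F\|^2
\end{equation}
for every finite set $I$. All constants $C,c>0$ below depend only on the cut-off functions.

Suppose the lemma is false. Passing to a subsequence, subtracting constants and rescaling, we may assume that $\int\chi f_k=0$ and $\|\chi f_k\|=1$.

We have $f_k=(f_k\circ A)\circ\varphi_k$, where $\varphi_k=A^{-1}g_k$ tends to the identity with all derivatives on compact sets. Hence, if $\eta,\tilde\eta$ are test functions and $\tilde\eta$ does not vanish on the support of $\eta$, then for each $A$ and all large $k$
\begin{equation}\label{comp}
\|\eta f_k\|\le C\|\tilde\eta\,(f_k\circ A)\|,\qquad\|\eta\,(f_k\circ A)\|\le C\|\tilde\eta f_k\| .
\end{equation}
It is important that $C$ does not depend on $A$.

Applying (\ref{comp}) to translations and using a partition of unity, we see that $f_k$ is bounded in $H^{-1}_{loc}$. Any weak limit is invariant under translations, so it is constant, and it is zero because $\int\chi f_k=0$. Thus $f_k\to0$ weakly. Also, by (\ref{comp}), for each $j$ and $A$ and all large $k$
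\begin{equation}\label{bounds}
\|\chi_jf_k\|\le C,\qquad\|\tilde\chi_j\,(f_k\circ A)\|\ge c .
\end{equation}

For $\lambda>1$ and a unit vector $\xi$, the average of $|\mathrm{diag}(\lambda,\lambda^{-1})\,g\xi|^{-2}$ over $g\in SU(2)$ is
$$
\int_0^1\frac{ds}{\lambda^2s+\lambda^{-2}(1-s)}=\frac{4\ln\lambda}{\lambda^2-\lambda^{-2}},
$$
which tends to $0$ as $\lambda\to\infty$. So for any $\theta>0$ there are $A_1,\dots,A_M\in SL_2(\mathbb C)$ with
$$
\frac1M\sum_i|A_i^*\xi|^{-2}\le\theta|\xi|^{-2}\quad\text{for all }\xi\ne0 .
$$

Put $F_k=\sum_{|j|\le R}\chi_jf_k$. By (\ref{loc}) and (\ref{bounds}) we have $\|F_k\|^2\le CR^4$ for large $k$. Each $A_i$ preserves volume. So, if $R$ is large enough, there are at least $cR^4$ indices $j$ such that $F_k\circ A_i=f_k\circ A_i$ on the support of $\tilde\chi_j$. By (\ref{loc}) and (\ref{bounds}) again, $\|F_k\circ A_i\|^2\ge cR^4$ for large $k$.

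The functions $F_k$ have a common compact support and tend to zero weakly, so $\hat F_k\to0$ uniformly on $|\xi|\le1$. Therefore
$$
cR^4\le\frac1M\sum_i\int\frac{|\hat F_k(\xi)|^2}{1+|A_i^*\xi|^2}\,d\xi\le2\theta\|F_k\|^2+o(1)\le2\theta CR^4+o(1).
$$
Since $c$ and $C$ do not depend on $\theta$, this is a contradiction.
\end{proof}

Now we magnify the Markov surface at the origin. The surfaces $\varepsilon^{-1}X$ tend, as $\varepsilon\to0$, to the cone
$$
X_0=\{x^2+y^2+z^2=0\}.
$$
Let $X_0^*\subset X_0$ consist of the points where at least one of $x^2,y^2,z^2$ is not real. This set is connected, since its complement has real dimension two.

\begin{prop}\label{local}
Every $q\in X_0^*$ has a neighbourhood $O_q\subset\mathbb C^3$ such that for all sufficiently small $\varepsilon>0$ every bounded measurable $\Gamma$-invariant function is almost everywhere constant on $X\cap\varepsilon O_q$.
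\end{prop}

\begin{proof}
The Dehn twist $D_x(x,y,z)=(x,z,xz-y)$ acts on $(y,z)$ by the matrix
$$
M_x=\begin{pmatrix}0&1\\-1&x\end{pmatrix},\qquad M_x^4=I-2xM_0+O(x^2).
$$
Some power of $D_x^4$ belongs to $\Gamma$. If $n\varepsilon\to t\in\mathbb R$, the rescaled maps $\varepsilon^{-1}D_x^{4n}\varepsilon$ converge locally uniformly on $\mathbb C^3$ to the map acting on $(y,z)$ by $\exp(-2txM_0)$. Up to the sign of $t$, this is the flow of the Hamiltonian $x^2$ for the Poisson bracket
$$
\{x,y\}=z,\qquad\{y,z\}=x,\qquad\{z,x\}=y .
$$
The same holds for $y^2$ and $z^2$. Let $\mathfrak g$ be the {\it real} Lie algebra generated by $x^2,y^2,z^2$. By the product formulas for the flows of sums and brackets (see e.g.\ \cite[Chapter 4]{Forst}), the local real time flow of any element of $\mathfrak g$ is a locally uniform limit of rescaled elements of $\Gamma$ as $\varepsilon\to0$.

Assume that $x^2(q)\notin\mathbb R$. The relations
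$$
\{x^2,y^2-z^2\}=8xyz,\qquad\{x^2,xyz\}=-2x^2(y^2-z^2)
$$
show that $\mathfrak g$ contains $P(x^2)(y^2-z^2)$ and $P(x^2)xyz$ for all real polynomials $P$. Such polynomials have arbitrary complex $2$-jets at the non-real point $x^2(q)$. Introduce the coordinates $(x,\vartheta)$ on the cone by
\begin{equation}\label{theta}
y=ix\cos\vartheta,\qquad z=ix\sin\vartheta .
\end{equation}
We see that the $2$-jets at $q$ of the elements of $\mathfrak g$ include those of all functions $P_1(x)\cos2\vartheta+P_2(x)\sin2\vartheta$ with holomorphic $P_1,P_2$. Modulo constants, these are all holomorphic $2$-jets.

Hence $\mathfrak g$ provides vector fields on $X_0$ with any value at $q$, and fields vanishing at $q$ with any traceless complex linear part. Take a chart centred at $q$, given by a linear projection, and magnify it by $1/r$. As $r\to0$, the flows of the first fields for time $r$ converge to arbitrary translations. The flows of the second fields for time $1$ converge to linear maps, which generate $SL_2(\mathbb C)$.

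The same projection gives charts on $\varepsilon^{-1}X$ for small $\varepsilon$. If the proposition fails, then for every $r$ there are arbitrarily small $\varepsilon$ with an invariant function which is non-constant on the $r$-ball of the chart. Choose $r_k\to0$, and then such $\varepsilon_k$ tending to zero sufficiently fast. By a diagonal argument the corresponding functions, written in the magnified charts, satisfy the assumptions of Lemma \ref{affine} for a countable dense set of affine maps, and hence for all of them. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be the indicator function of an invariant measurable set. The constant given by Proposition \ref{local} does not depend on $\varepsilon$, since the sets $X\cap\varepsilon O_q$ overlap for close values of $\varepsilon$. For the same reason it is locally constant in $q$. As $X_0^*$ is connected, we obtain a single constant $f_0$.

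Let $\phi\notin\CC$ be generic. We claim that its orbit meets one of these sets. By Proposition \ref{descent} there are points $\phi_k\in\Gamma\phi$ and $\varepsilon_k\to0$ such that $\phi_k/\varepsilon_k\to q\in X_0\setminus\{0\}$. If $q\in X_0^*$ we are done. Otherwise one of the coordinates of $q$, say $x$, is real and non-zero.

Apply (\ref{fan}) to the first coordinate of $\phi_k$. It is non-real and tends to zero, so $u>0$ and, along a subsequence, $h\to\pm i\pi/2$. The twist $D_x$ adds $h$ to $t_0$. Applying a suitable power of it which lies in $\Gamma$, we can arrange that $\re t_0\to1$. Along a subsequence the new points $\phi_k/\varepsilon_k$ converge to a point (\ref{theta}) with the same real $x$ and with $|\im\vartheta|=1$. The flow of $x^2$ changes $\re\vartheta$ arbitrarily, and for $\re\vartheta=\pi/4$ the number $y^2$ is not real. Since this flow is a limit of rescaled elements of $\Gamma$, the claim follows.

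Thus countably many open sets, on each of which $f=f_0$ almost everywhere, cover almost all of $X\setminus\CC$. Since $\CC\setminus\QF$ is null, $f=f_0$ almost everywhere on $X\setminus\QF$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} describes typical orbits only. There are exceptional ones: for example, the triples with one real and two imaginary coordinates form an invariant real surface through the origin. It would be interesting to classify all orbit closures.

In Section 5 we needed only the positivity of the exponent $\chi$. A natural question is how it compares with the exponent of the same path on the Euclid tree studied in \cite{SV}. Such a comparison might give the Hausdorff dimension of $\CC\setminus\QF$.

Finally, Sections 2--5 make essential use of the parabolic commutator. We do not know how far they extend to the surfaces $x^2+y^2+z^2=xyz+D$, or to other topological types.

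\end{document}
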